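\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title[ANTI-SELF-DUAL METRICS AND K3 SURFACES]{ANTI-SELF-DUAL METRICS ON CONNECTED SUMS WITH K3 SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented four-manifold admits an anti-self-dual metric after connected sum with sufficiently many K3 surfaces. This is a spin counterpart of a theorem of Taubes. The method is a gluing construction on several scales. We first show that the connected sum of $k\ge4$ K3 surfaces has an unobstructed anti-self-dual metric, although every summand is obstructed. We then show that any unobstructed anti-self-dual manifold which is not locally conformally flat can replace the projective plane in Taubes's theorem. In particular, every finitely presented group is the fundamental group of a closed spin anti-self-dual manifold.
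\end{abstract}

\maketitle

\section{Introduction}

A basic problem in four-dimensional geometry is to decide which manifolds carry an anti-self-dual (ASD, for short) metric, that is, a metric whose self-dual Weyl curvature $W^+$ vanishes. Such a metric minimizes the $L^2$-norm of the Weyl tensor, and its twistor space is a complex threefold \cite{AHS}. This paper treats the problem for spin manifolds. Donaldson-Friedman \cite{DF} and Floer \cite{Floer} constructed ASD metrics on connected sums of copies of $\CPb$ by gluing. The general existence theorem of the subject is the following.

\begin{theorem}[\cite{Taubes}]\label{thm:Taubes}
For every closed oriented four-manifold $M$, the manifold $M\#k\CPb$ admits an ASD metric for $k\gg0$.
\end{theorem}

The manifolds in Theorem \ref{thm:Taubes} are never spin. To our knowledge, the only simply connected spin manifolds for which the literature provides ASD metrics are $S^4$ and the K3 surface. Under the additional condition of scalar-flatness, K3 is the only one possible (see \cite[Proposition 1.1]{LM}).

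An ASD manifold has nonpositive signature, so the natural spin substitute for $\CPb$ is K3. The difficulty is that hyperk\"ahler metrics on K3 are \textit{obstructed}: the linearization of $W^+$ has a five-dimensional cokernel. Hence the gluing theorems for unobstructed summands \cite{DF,Floer,KS} do not apply. Donaldson-Friedman removed the obstruction by adding projective planes.

\begin{theorem}[{\cite{DF}, see also \cite[Theorem 2]{Kim}}]\label{thm:DF}
The manifold $kK3\#n\CPb$ admits an ASD metric if $k\ge1$ and $n\ge2k+1$.
\end{theorem}

We use the following setup.

\begin{setup}\label{setup}
Let $M$ be a closed connected oriented smooth four-manifold. The K3 surface has its complex orientation, and $kY$ denotes the connected sum of $k$ copies of $Y$.
\end{setup}

Our main theorem is the spin analogue of Theorem \ref{thm:Taubes}.

\begin{theorem}\label{thm:main}
In Setup \ref{setup}, the manifold $M\#kK3$ admits an ASD metric for all $k\gg0$.
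\end{theorem}

It follows from two results. The first shows that no projective plane is needed in Theorem \ref{thm:DF} once $k\ge4$.

\begin{theorem}\label{thm:K3}
For every $k\ge4$, the manifold $kK3$ admits an unobstructed ASD metric.
\end{theorem}

For the proof, we attach $k$ small K3 surfaces to $S^4$. Each of them produces a curvature field, and the obstruction of each is, to leading order, the sum of the fields of the others. We find configurations in which these sums vanish transversally. The computation of a leading obstruction from the Weyl tensors at the gluing points goes back to \cite{DF}; see also \cite{GV}. Nondegenerate balanced configurations are familiar from minimal surface theory, for instance \cite{Traizet}. No such configuration exists for $k=2,3$ (Remark \ref{rem:small}), and we do not decide whether $2K3$ and $3K3$ admit ASD metrics.

The second result extends Theorem \ref{thm:Taubes} to other summands.

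\begin{theorem}\label{thm:general}
In Setup \ref{setup}, let $Y$ be a closed connected unobstructed ASD manifold which is not locally conformally flat. Then $M\#NY$ admits an ASD metric for all $N\gg0$.
\end{theorem}

The idea of cancelling $W^+$ on average by many small summands is due to Taubes \cite{Taubes}. We carry it out by a two-scale argument, which does not use Theorem \ref{thm:Taubes}. We divide $M$ into small cells, solve the equation up to one constant tensor per cell, and remove these tensors by adjusting the sizes of the summands. We give no effective bound for $N$.

\subsection*{Outline}
Section \ref{sec:K3} concerns connected sums of K3 surfaces. Subsection \ref{sec:pre} contains the linear theory and the local models. Subsection \ref{sec:balanced} constructs balanced configurations, Subsection \ref{sec:app} constructs approximate solutions, and Subsection \ref{sec:proofK3} proves Theorem \ref{thm:K3}. Section \ref{sec:general} follows a similar plan and proves Theorems \ref{thm:general} and \ref{thm:main}. Section \ref{sec:examples} gives examples.

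\section{Connected sums of K3 surfaces}\label{sec:K3}

\subsection{Preliminaries}\label{sec:pre}
For a metric $g$, let $\cS_g$ be the bundle of trace-free symmetric endomorphisms of $\Lambda^+$. We identify the tensor bundles of two metrics by the positive square root of the endomorphism relating them. For a trace-free symmetric endomorphism $h$ of the tangent bundle, let $\cW_g(h)\in\Gamma(\cS_g)$ be the self-dual Weyl curvature of $g(e^h\cdot,\cdot)$. Then
\begin{equation}\label{eq:structure}
\begin{split}
\cW_g(h)&=F_0(h)*\mathrm{Rm}+F_1(h)*\nabla^2h+F_2(h)*\nabla h*\nabla h\\
&=W^+(g)+D_gh+Q_g(h),
\end{split}
\end{equation}
where the $F_i$ are universal smooth functions, $D_g$ is linear, and $Q_g$ vanishes to second order at $h=0$. Conformal covariance reads
\begin{equation}\label{eq:conformal}
\cW_{e^{2u}g}(h)=e^{-2u}\cW_g(h),\qquad D_{e^{2u}g}^*(e^{-2u}\Psi)=e^{-4u}D_g^*\Psi .
\end{equation}
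An ASD metric on a closed manifold is \textit{unobstructed} if $\ker D_g^*=0$. We use two known facts.
\begin{enumerate}
\item The round $S^4$ is unobstructed. For a hyperk\"ahler metric on K3, the space $\ker D_g^*$ is the five-dimensional space of parallel sections of $\cS_g$ \cite{DF,Itoh}.
\item A Bach-flat metric of class $C^{6,1/2}$, in particular an ASD metric of this class, is conformal to a metric which is smooth in a suitable atlas \cite{LS}. The new atlas is $C^1$-compatible with the old one, so the diffeomorphism type is unchanged. It therefore suffices to find solutions of class $C^{6,1/2}$.
\end{enumerate}

Let $e$ be the Euclidean metric on $\R^4$, and let $\cS^\pm$ be the spaces of self-dual and anti-self-dual algebraic Weyl tensors. Up to a nonzero constant, $(D_e^*\Psi)_{ab}=\partial_c\partial_d\Psi_{acbd}$. The stabilizer of a nonzero covector acts irreducibly on $\cS^+$, so $D_eD_e^*$ is a nonzero multiple of $\Delta^2$. Hence $D_gD_g^*$ is elliptic for every $g$. On a closed manifold we put $G=D_g^*(D_gD_g^*)^{-1}$, where the inverse is extended by zero on $\ker D_g^*$. This is a pseudodifferential operator of order $-2$, and
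\begin{equation}\label{eq:green}
D_gG=I-\Pi,\qquad |\nabla_x^i\nabla_y^jG(x,y)|\le C_{ij}\,d(x,y)^{-2-i-j},
\end{equation}
where $\Pi$ is the orthogonal projection onto $\ker D_g^*$.

All our metrics come with a \textit{scale function} $\rho>0$, such that $\rho(x)^{-2}g$ has uniformly bounded geometry on a ball of fixed radius about each point $x$. We write $|T|_j(x)$ for the $C^{j,1/2}$-norm, on this rescaled ball, of the components of $T$ in a $g$-orthonormal frame. Thus every derivative is counted with a factor $\rho$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the small parameters.

A \textit{logarithmic cutoff} between radii $r_1\ll r_2$ is a function $\eta$ obtained by composing a fixed cutoff function with $\log(\rho/r_1)/\log(r_2/r_1)$. It satisfies
\begin{equation}\label{eq:log}
\rho^2|[D_g,\eta]h|_4\lesssim |h|_6/\log(r_2/r_1).
\end{equation}

\begin{lemma}\label{lem:green}
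Let $(Y,g)$ be closed, and let $\rho$ be the distance to a nonempty finite subset.
\begin{enumerate}
\item If $\rho^2|f|_4\le\rho^{-3/2}$, then $|Gf|_6\lesssim\rho^{-3/2}$.
\item If $g$ is ASD and unobstructed, then $D_g$ has a linear right inverse $G'$ such that $\rho^2|f|_4\le\rho^{3/2}$ implies $|G'f|_6\lesssim\rho^{3/2}$. In a smooth family of such metrics, $G'$ depends continuously on the metric in the corresponding operator norm.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, the part of $f$ supported within distance $\rho(x)/2$ of $x$ is handled by the rescaled H\"older estimate for operators of order $-2$. The rest is handled by differentiating the kernel. For (1), the bound \eqref{eq:green} reduces the claim to
$$\int d(x,y)^{-2}\rho(y)^{-7/2}\,dy\lesssim\rho(x)^{-3/2}.$$

For (2), we have $\Pi=0$ and $|f|\le\rho^{-1/2}$. Use normal coordinates at a point of the finite subset. The integrals defining $h=Gf$ and its first derivatives at the origin converge. Let $h^{(1)}$ be the resulting affine Taylor polynomial, and put $r=|x|$. Splitting the integral at $|y|=2r$, we get
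\begin{align*}
|h(x)-h^{(1)}(x)|\lesssim{}&\int_{|y|\le2r}\bigl(|x-y|^{-2}+|y|^{-2}+r|y|^{-3}\bigr)|y|^{-1/2}dy\\
&+r^2\int_{|y|\ge2r}|y|^{-9/2}dy\ \lesssim\ r^{3/2},
\end{align*}
and similarly $|h-h^{(1)}|_6\lesssim r^{3/2}$. Near each point of the subset, define a vector field by cutting off
$$V_a=\tfrac12h_{ab}(0)x^b+\tfrac14(\partial_bh_{ac}+\partial_ch_{ab}-\partial_ah_{bc})(0)\,x^bx^c .$$
The trace-free part $(\mathcal L_Vg)_0$ is smooth and has the same $1$-jet as $h$. It lies in $\ker D_g$ because $W^+(g)=0$. Thus $G'f=h-(\mathcal L_Vg)_0$ has the required properties. The last assertion holds because $G$ is then a continuous family of pseudodifferential operators.
\end{proof}

\begin{definition}
A \textit{bubble} is a closed ASD manifold $(Y,g_Y)$ with an orientation-reversing normal coordinate chart $y$, $|y|<3$, centered at a point where the Ricci tensor vanishes. Its \textit{charge} $W\in\cS^+$ is the curvature tensor at that point, written in these coordinates. Its \textit{core} is $Y\setminus\{|y|<1\}$.
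\end{definition}

The charge is self-dual because the chart reverses the orientation. We have $(g_Y)_{ab}=e_{ab}-\frac13W_{acbd}y^cy^d+O(|y|^3)$. Fix a smooth positive function $\varphi$ on the complement of the center, equal to $|y|^{-2}$ for $|y|\le1$, and put $g_Y^\epsilon=\epsilon^2\varphi^2g_Y$. The coordinates $x=\epsilon y/|y|^2$ are positively oriented. Their differential is a multiple of the reflection $R_x$ in the hyperplane $x^\perp$, and $R_x$ fixes the tensor $W_{acbd}x^cx^d$. Hence, for $|x|\ge\epsilon$,
\begin{equation}\label{eq:expansion}
g_Y^\epsilon=e+\epsilon^2\Gamma_W+O(\epsilon^3|x|^{-3}),\qquad (\Gamma_W)_{ab}=-\frac{W_{acbd}x^cx^d}{3|x|^4}.
\end{equation}
This expansion may be differentiated in $x$ and in any smooth parameter.

The reflection $R_x$ exchanges $\cS^+$ and $\cS^-$. For $Z\in\cS^-$, put
$$\Psi_Z(x)=|x|^{-4}R_xZ .$$
This is the inversion of a constant section. By \eqref{eq:conformal}, it solves $D_e^*\Psi_Z=0$ away from the origin, and it extends smoothly over the point at infinity of $S^4$.

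\begin{lemma}\label{lem:source}
There is a constant $c_0\neq0$ with the following property. Let $\chi$ be a compactly supported function equal to $1$ near the origin, and put
$$I(\Psi)=\int_{\R^4\setminus\{0\}}\langle D_e(\chi\Gamma_W),\Psi\rangle .$$
If $\Psi$ is smooth and $D_e^*\Psi=0$ near the support of $\chi$, then $I(\Psi)=-c_0\langle W,\Psi(0)\rangle$. Moreover, $I(\Psi_Z)=0$ for all $Z\in\cS^-$.
\end{lemma}

\begin{proof}
Since $W$ is trace-free, $(\Gamma_W)_{ab}=\frac16W_{acbd}\partial_c\partial_d\log|x|$. This is a nonzero multiple of $D_e^*(W\log|x|)$. Therefore the distribution $D_e\Gamma_W$ is a nonzero multiple of $W\Delta^2\log|x|$, that is, $c_0W$ times the Dirac mass at the origin. The distribution $D_e(\chi\Gamma_W)$ annihilates $\Psi$, which gives the first formula.

The number $I(\Psi_Z)$ does not depend on $\chi$, since the difference of two cutoffs is compactly supported away from the origin. Replacing $\chi$ by $\chi(\cdot/s)$ multiplies it by $s^{-4}$. Hence it vanishes.
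\end{proof}

We need K3 bubbles whose charges fill an open set. For this we use a theorem of Foscolo \cite[Theorems 1.1 and 6.15]{Foscolo}. It states that any eight ALF gravitational instantons of dihedral type, together with finitely many of cyclic type, whose Euler characteristics add up to $24$, arise as the bubbles of a collapsing sequence of hyperk\"ahler metrics on K3. Take seven $D_2$ spaces, one $D_0$ space and one $A_1$ space. Then suitable rescalings of the K3 metrics converge on compact sets to the two-center Taub-NUT metric. The convergence is smooth by elliptic regularity for Einstein metrics.

\begin{lemma}\label{lem:K3}
Let $W^0\in\cS^+$ be nonzero and sufficiently small, with $\det W^0=0$. Then there is a smooth family of hyperk\"ahler metrics $g_W$ on K3, for $W$ near $W^0$, and a fixed chart $y$, such that $(K3,g_W,y)$ is a bubble of charge $W$.
\end{lemma}

\begin{proof}
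For a Gibbons-Hawking metric with harmonic potential $V$ on $\R^3$, the nonzero half of the curvature is a nonzero constant multiple of $V^{-2}T$, where
$$T=\nabla^2V-3V^{-1}dV\otimes dV+V^{-1}|dV|^2\,\mathrm{id}.$$
Indeed, by scaling and rotational symmetry it is a combination of the trace-free parts of $V^{-2}\nabla^2V$ and $V^{-3}dV\otimes dV$. The ratio of the coefficients is fixed by the flat case $V=1/(2|x|)$.

Up to scaling, the two-center Taub-NUT metric has
$$V=c+\frac1{2|x-\nu|}+\frac1{2|x+\nu|},\qquad c>0,\quad|\nu|=1 .$$
At the point of the plane $\nu^\perp$ at distance $s$ from the origin, put $R=\sqrt{1+s^2}$. By symmetry, the axial and the angular directions are eigenvectors of $T$. Their eigenvalues are
$$R^{-5}\Bigl(2-s^2\frac{cR}{cR+1}\Bigr)\qquad\text{and}\qquad R^{-5}\Bigl(\frac{s^2}{cR+1}-R^2\Bigr).$$
The first has a simple zero at some $s>0$, and the second is negative. As $T$ is trace-free, $\det T$ has a simple zero along this ray, at a point where $T\neq0$. By Foscolo's theorem, some hyperk\"ahler K3 surface contains a curve along which $\det W^-$ has a simple zero, at a point where $W^-\neq0$.

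At this point the eigenvalues are $(\mu,0,-\mu)$ with $\mu>0$. Choose a point of the curve, an orientation-reversing orthonormal frame there, and a constant rescaling of the metric, and record the curvature tensor in $\cS^+$. This map takes the value $W^0$. It is a submersion there: the eigenvalues are distinct, so rotations give three directions, and the scale and the determinant give the other two. Smallness of $W^0$ ensures that the normal chart has radius greater than $3$. Choose a local section of the submersion, and pull back the metrics by diffeomorphisms which identify the normal charts.
\end{proof}

\subsection{Balanced configurations}\label{sec:balanced}
For distinct points $p_1,\dots,p_k\in\R^4$ and tensors $W_1,\dots,W_k\in\cS^+$, we write $a=(p_i,W_i)_i$ and define $B(a)\in(\cS^-)^k$ by
$$B_i(a)=\sum_{j\neq i}|p_i-p_j|^{-4}R_{p_i-p_j}W_j .$$

\begin{proposition}\label{prop:balanced}
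For every $k\ge4$, there is a point $a_0$ such that $B(a_0)=0$, the differential of $B$ at $a_0$ is surjective, and $W_i\neq0$, $\det W_i=0$ for all $i$.
\end{proposition}

We take the points $p_i=z_i$ in a plane $\C\subset\R^4$. For $z\in\C^*$, the map $R_1R_z$ rotates this plane through $-2\arg z$ and fixes its orthogonal complement. It therefore rotates $\Lambda^+$ through $-2\arg z$ about a fixed axis. Accordingly $\cS^+=\R\oplus\C\oplus\C$, where $R_1R_z$ acts on the summands by $(\bar z/z)^m$, $m=0,1,2$. The nonzero elements of the last summand have eigenvalues $(\mu,0,-\mu)$. The linear map $(W_i)\mapsto(R_1B_i)$ is thus the direct sum of three symmetric matrices $A_m$ with zero diagonal and
$$(A_m)_{ij}=\kappa_m(z_i-z_j),\qquad\kappa_m(z)=|z|^{-4}(\bar z/z)^m .$$
Each $\kappa_m$ is even and multiplicative, and $\kappa_2(z)=z^{-4}$ is holomorphic.

\begin{definition}
A configuration $z\in\C^k$ of distinct points is \textit{good} if
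\begin{enumerate}
\item $A_0$ and $A_1$ are invertible;
\item the function $\det A_2$ vanishes at $z$ and has nonzero differential there;
\item a vector $c$ spanning $\ker A_2$ has no zero entry.
\end{enumerate}
\end{definition}
Condition (2) implies that the adjugate of $A_2$ is nonzero. So $\ker A_2$ is a line, and the adjugate is a nonzero multiple of $cc^T$.

\begin{lemma}\label{lem:good}
Good configurations exist for every $k\ge4$.
\end{lemma}

\begin{proof}
\textit{The case $k=4$.} Write $z_{ij}=z_i-z_j$, and let $t=z_{12}z_{34}/(z_{14}z_{23})$. Then $z_{13}z_{24}/(z_{14}z_{23})=1+t$. Expanding the determinant gives
$$\det A_m=\kappa_m(z_{14}z_{23})^2(\alpha+\beta+1)(\alpha+\beta-1)(\alpha-\beta+1)(\alpha-\beta-1),$$
where $\alpha^2=\kappa_m(t)$ and $\beta^2=\kappa_m(1+t)$. Put $u=-t(1+t)$, and choose $t$ so that $u=\sqrt2-1$. Since $u>1/4$, the number $t$ is not real, $1+t=-\bar t$ and $|t|^2=u$. For each $m$ we may take $\beta=\bar\alpha$, so the last two factors are nonzero.

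For $m=0$, we have $\alpha+\beta=2/u\neq\pm1$. For $m=1$, we take $\alpha=\bar t/|t|^3$ and get $\alpha+\beta=-u^{-3/2}\neq\pm1$. For $m=2$, we have, for all $t$,
$$\alpha+\beta=t^{-2}+(1+t)^{-2}=(1-2u)/u^2 .$$
This equals $1$ at the chosen point, and its derivative $-(1+2t)(2u-2)/u^3$ is nonzero. This proves (1) and (2). A symmetric $3\times3$ matrix with zero diagonal has determinant twice the product of its upper entries. Hence the principal $3\times3$ minors of $A_2$ are nonzero, and (3) follows.

\textit{The case $k=5$.} Take the points $0,\pm1,\pm w$, and put $\sigma_m=\kappa_m(1-w)+\kappa_m(1+w)$. Splitting into even and odd vectors gives $\det A_m=-2\kappa_m(w)E_mO_m$, where
\begin{align*}
E_m&=\kappa_m(2)+\kappa_m(2w)-2\sigma_m,\\
O_m&=\kappa_m(2)\kappa_m(2w)-\bigl(\kappa_m(1-w)-\kappa_m(1+w)\bigr)^2 .
\end{align*}
With $v=w^2+w^{-2}$, the equation $E_2=0$ becomes $v^3-4v^2-60v-384=0$. The roots are simple, and equal $11.82$ and $-3.91\pm4.15\sqrt{-1}$ to two decimals. Hence $E_2$ has a simple zero at a point $w$ which is $0.98+2.18\sqrt{-1}$ to two decimals. At this point,
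\begin{gather*}
|\kappa_m(2)|=\tfrac1{16},\qquad|\kappa_m(2w)|<0.002,\qquad\operatorname{Re}\kappa_1(1-w)<-0.04,\\
0.043<|\kappa_m(1-w)|<0.045,\qquad0.013<|\kappa_m(1+w)|<0.014 .
\end{gather*}
It follows that $O_m\neq0$ for all $m$, that $E_0<0$, and that $\operatorname{Re}E_1>0$. This proves (1) and (2). The kernel vector has entries $\kappa_2(2w)-\sigma_2$ at $0$, $-\kappa_2(w)$ at $\pm1$, and $1$ at $\pm w$. These are nonzero because $|\sigma_2|>0.029$.

\textit{From $k$ to $k+2$.} Let $z$ be good. Choose a new point $z_*$ at which the nonzero rational function $\phi(\zeta)=\sum c_j(\zeta-z_j)^{-4}$ does not vanish. Add the points $z_*$ and $z_*+s$, with $s>0$ small. The new matrices are
$$\begin{pmatrix}A_m&b_m\\b_m^T&s^{-4}C\end{pmatrix},\qquad C=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
As $s\to0$, the Schur complements $A_m-s^4b_mCb_m^T$ converge to $A_m$, locally uniformly in the first $k$ points. Hence (1) persists, and (2) holds at a configuration $z'$ which tends to $z$. The kernel is spanned by $(c',-s^4Cb_2^Tc')$ with $c'\to c$. Both entries of $b_2^Tc'$ tend to $\phi(z_*)\neq0$, so (3) holds.
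\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balanced}]
Take a good configuration, and let $W_i$ be the element $c_i$ of the last summand of $\cS^+$. Then $B=0$, $W_i\neq0$ and $\det W_i=0$. Variations of the $W_i$ give all directions except the cokernel of $A_2$, which is the complex line detected by $c^T$. A variation of the points in the plane contributes $c^T\dot A_2c$ to this line. This is a nonzero multiple of the variation of $\det A_2$, so it takes every complex value.
\end{proof}

\begin{remark}\label{rem:small}
Two or three points always lie in a plane, and then all the $A_m$ are invertible. So for $k=2,3$, the equation $B=0$ forces every $W_i$ to vanish.
\end{remark}

\subsection{Approximate solutions}\label{sec:app}
Fix $a_0=(p_i^0,W_i^0)_i$ as in Proposition \ref{prop:balanced}. By homogeneity, we may assume that the points are at mutual distance greater than $8$, and that Lemma \ref{lem:K3} applies to each $W_i^0$. Let $g_S$ be a metric on $S^4$ in the round conformal class which is Euclidean on a large ball containing the points. Fix a cutoff function $\chi$ on $\R^4$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

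For $a$ near $a_0$ and $\epsilon$ small, replace the ball $|x-p_i|<\epsilon$ by the core of the bubble $(K3,g_{W_i})$. This produces the manifold $kK3$. We define a metric $g_a$ on it as follows.
\begin{itemize}
\item On the $i$th core and the \textit{neck} $\epsilon\le|x-p_i|\le1$, it is $g_{W_i}^\epsilon$.
\item On the \textit{annulus} $1\le|x-p_i|\le2$, it is $\chi g_{W_i}^\epsilon+(1-\chi)e$, with $\chi$ centered at $p_i$.
\item Elsewhere it is $g_S$.
\end{itemize}
The scale function is $\rho=\epsilon$ on the cores, $\rho=|x-p_i|$ on the necks, and $\rho=1$ elsewhere. We pull back by diffeomorphisms of $S^4$ which are translations on the balls $|x-p_i^0|\le3$. Then $g_a$ is a family of metrics on a fixed manifold, and all its $a$-derivatives are bounded in the norms $|\cdot|_j$, uniformly in $\epsilon$. We identify the bundles of $g_a$ with those of $g_{a_0}$.

The tensor $W^+(g_a)$ is supported in the annuli. By \eqref{eq:expansion}, on the $i$th annulus we have
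\begin{equation}\label{eq:error}
W^+(g_a)=\epsilon^2D_e(\chi\Gamma_{W_i})+O(\epsilon^3),
\end{equation}
together with all derivatives in $x$ and $a$. We use the norms
$$\|h\|=\sup\rho^{-3/2}|h|_6,\qquad\|f\|=\sup\rho^{1/2}|f|_4 .$$

Fix a nonzero function $\zeta\ge0$ on K3, supported in the interior of the core. For $\lambda_i\in\cS^-$, let $\tilde\lambda_i$ be the $g_{W_i^0}$-parallel section with value $\lambda_i$ at the center of the chart. For $\lambda=(\lambda_i)$, let $b(\lambda)$ be the section which equals $\epsilon^{-1/2}\varphi^{-2}\zeta\tilde\lambda_i$ on the $i$th core and vanishes elsewhere. By \eqref{eq:conformal}, it corresponds to $\epsilon^{3/2}\zeta\tilde\lambda_i$ for the metric $g_{W_i^0}$. Its norm is comparable to $|\lambda|$.

\begin{lemma}\label{lem:inverse}
For small $\epsilon$, the operator $L(h,\lambda)=D_{g_{a_0}}h-b(\lambda)$ has a right inverse $P$ whose norm is bounded independently of $\epsilon$.
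\end{lemma}

\begin{proof}
Let $\|f\|\le1$, and split $f=f_{\rm in}+f_{\rm out}$ by the cutoff $\chi((x-p_i^0)/\epsilon^{1/2})$ in each neck.

Regard $f_{\rm out}$ as a section on $S^4$, and apply Lemma \ref{lem:green} (2). Multiply the solution by a logarithmic cutoff which vanishes for $\rho\le\epsilon^{3/4}$ and equals $1$ for $\rho\ge\epsilon^{1/2}$. On its support, $g_{a_0}$ differs from $g_S$ by $O(\epsilon^2/\rho^2)=O(\epsilon^{1/2})$.

Regard $f_{\rm in}$ as a section on the K3 surfaces by \eqref{eq:conformal}. There the weight $\rho^{3/2}$ becomes $\epsilon^{3/2}|y|^{-3/2}$, so $f_{\rm in}$ is integrable, with $L^1$-norm $O(\epsilon^{3/2})$. Choose $\lambda=O(1)$ such that $f_{\rm in}+b(\lambda)$ is orthogonal to the parallel sections, and apply Lemma \ref{lem:green} (1) to this sum. Multiply the solution by a logarithmic cutoff which equals $1$ for $\rho\le2\epsilon^{1/2}$ and vanishes for $\rho\ge\epsilon^{1/4}$.

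The sum $h$ of the two pieces is linear in $f$ and satisfies $\|h\|\lesssim1$. By \eqref{eq:log}, we have $\|L(h,\lambda)-f\|\lesssim1/|\log\epsilon|$. A Neumann series gives $P$.
\end{proof}

\begin{proposition}\label{prop:app}
There is a neighborhood $U$ of $a_0$, independent of $\epsilon$, such that for small $\epsilon$ there is a smooth family $(h_a,\lambda_a)$, $a\in U$, with
\begin{equation}\label{eq:modulo}
\cW_{g_a}(h_a)=b(\lambda_a),\qquad\|h_a\|+\|\partial_ah_a\|\lesssim\epsilon^2 .
\end{equation}
Moreover, the linearization of $\cW_{g_a}(h)-b(\lambda)$ in $(h,\lambda)$ at $(h_a,\lambda_a)$ is surjective.
\end{proposition}

\begin{proof}
Write $(h,\lambda)=Pf$ and $\mathcal F(a,f)=\cW_{g_a}(h)-b(\lambda)$. Then $\partial_f\mathcal F(a_0,0)=I$. By \eqref{eq:error}, both $\mathcal F(a,0)$ and $\partial_a\mathcal F(a,0)$ are $O(\epsilon^2)$. Since $\rho\le1$, formula \eqref{eq:structure} shows that the second derivatives of $\mathcal F$ are bounded on a fixed neighborhood of $(a_0,0)$, uniformly in $\epsilon$. Hence $\|\partial_f\mathcal F-I\|\le1/2$ on a smaller fixed neighborhood. The contraction principle gives a smooth family of solutions $f_a=O(\epsilon^2)$. Finally, $\partial_a\mathcal F(a,f_a)=O(\epsilon^2+\|f_a\|)$, which gives $\partial_af_a=O(\epsilon^2)$.
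\end{proof}

\subsection{Proof of Theorem \ref{thm:K3}}\label{sec:proofK3}
We compute $\lambda_a$ by pairing \eqref{eq:modulo} with approximate elements of the cokernel. For an index $i$ and $Z\in\cS^-$, let $\tilde Z$ be the $g_{W_i}$-parallel section with value $Z$ at the center of the chart. We define $\Psi=\Psi_{i,Z,a}$ as follows.
\begin{itemize}
\item On the $i$th core and neck, $\Psi=\epsilon^{-2}\varphi^{-2}\tilde Z$.
\item On the rest of $S^4$, including the other necks, $\Psi$ is $\epsilon^2\Psi_Z(x-p_i)$, transferred to $g_S$ by \eqref{eq:conformal}. It is cut off on $\epsilon\le|x-p_j|\le2\epsilon$ for $j\ne i$, and it vanishes on the other cores.
\item On the $i$th annulus, these two sections differ by $O(\epsilon^3)$, and we interpolate between them.
\end{itemize}
Define $\Theta(a)\in(\cS^-)^k$ by
$$\langle\Theta_i(a),Z\rangle=\int\langle\cW_{g_a}(h_a),\Psi_{i,Z,a}\rangle\,d\mathrm{vol}_{g_a}.$$

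\begin{lemma}\label{lem:obstruction}
We have $\Theta=-c_0\epsilon^4B+O(\epsilon^5)$ in $C^1(U)$.
\end{lemma}

\begin{proof}
Let $|Z|\le1$. We estimate the three terms of \eqref{eq:structure}. By \eqref{eq:error} and Lemma \ref{lem:source}, the $i$th annulus contributes $O(\epsilon^5)$ to the first term, and altogether
\begin{align*}
\int\langle W^+(g_a),\Psi\rangle&=-c_0\epsilon^4\sum_{j\neq i}\langle W_j,\Psi_Z(p_j-p_i)\rangle+O(\epsilon^5)\\
&=-c_0\epsilon^4\langle B_i(a),Z\rangle+O(\epsilon^5).
\end{align*}

For the other terms, note that $\int\rho^{\gamma-4}\,d\mathrm{vol}\lesssim1$ for every $\gamma>0$. The section $D_{g_a}^*\Psi$ vanishes on the cores, on the $i$th neck, and on the region where $g_a=g_S$. It is $O(\epsilon^3)$ on the $i$th annulus. On the other necks and annuli, we have $|\Psi|_2\lesssim\epsilon^2$ and $|g_a-e|_2\lesssim\epsilon^2/\rho^2$. Hence $\rho^4|D_{g_a}^*\Psi|\lesssim\epsilon^4$ there, including on the cutoff region, where $\rho$ is comparable to $\epsilon$. Since $|h_a|\lesssim\epsilon^2\rho^{3/2}$, we get
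$$\int\langle D_{g_a}h_a,\Psi\rangle=\int\langle h_a,D_{g_a}^*\Psi\rangle=O(\epsilon^5).$$
Finally, $\rho^2|Q_{g_a}(h_a)|\lesssim\epsilon^4\rho^3$ and $\rho^2|\Psi|\lesssim\epsilon^2\rho^{-2}$ everywhere. So the last term is $O(\epsilon^6)$.

The vanishing statements hold for every $a$. The bounds on $g_a$, $W^+(g_a)$, $\Psi$ and $h_a$ used above also hold for their first $a$-derivatives, by \eqref{eq:expansion}, \eqref{eq:error} and \eqref{eq:modulo}. Hence the same estimates hold for $\partial_a\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
By Proposition \ref{prop:balanced} and Lemma \ref{lem:obstruction}, for small $\epsilon$ the map $\Theta$ has a zero $a_*\in U$ at which its differential is surjective. By \eqref{eq:modulo},
$$\langle\Theta_i(a),Z\rangle=\epsilon^{3/2}\int_{K3}\zeta\langle\tilde\lambda_{a,i},\tilde Z\rangle .$$
This pairing of $\lambda_{a,i}$ and $Z$ is positive definite for $a=a_0$. After shrinking $U$ at the outset, it is nondegenerate on $U$. Hence $\lambda_{a_*}=0$, and $\partial_a\lambda_a$ is surjective at $a_*$. In particular, the metric $g_*=g_{a_*}(e^{h_{a_*}}\cdot,\cdot)$ is ASD.

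Since $W^+(g_*)=0$, the derivative of $W^+$ along any family of metrics through $g_*$ lies in the range of $D_{g_*}$. Differentiating \eqref{eq:modulo} in $a$, we see that this range contains every $b(\lambda)$. By the last assertion of Proposition \ref{prop:app}, it then contains every section of class $C^{4,1/2}$. An element of $\ker D^*$ for the smooth representative of $[g_*]$ is orthogonal to this range, so it is zero.
\end{proof}

\section{Connected sums with an arbitrary four-manifold}\label{sec:general}

\subsection{Preliminaries}
Let $M$ and $Y$ be as in Theorem \ref{thm:general}, and fix any metric $g_0$ on $M$. Choose a point of $Y$ where $W^-\neq0$. After a conformal change, the Ricci tensor vanishes there, and after a rescaling, $Y$ is a bubble with nonzero charge.

Rotating the chart rotates the charge. Since $\cS^+$ is a nontrivial irreducible representation, the convex hull of the orbit contains $0$ in its interior. We can therefore choose charges $W_1,\dots,W_m$ in the orbit which span $\cS^+$, and numbers $s_j^0\in(0,1/2]$ with $\sum s_j^0W_j=0$. Hence there are $t_0>0$ and affine functions $s_j$ on $\cS^+$ such that
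\begin{equation}\label{eq:span}
\sum_{j=1}^ms_j(T)W_j=T,\qquad0<s_j(T)\le1\quad\text{for }|T|\le t_0 .
\end{equation}
For $0<s\le1$, we obtain a bubble of charge $sW_j$ as follows. Pull back the metric by a diffeomorphism which equals $y\mapsto\sqrt s\,y$ on the chart, and multiply it by $s^{-1}$. These bubbles are unobstructed, have a fixed chart, and can be chosen to depend smoothly on $s$.

For small $\delta$, let $\{x_c\}$ be a maximal $\delta$-separated subset of $M$. We refer to the indices $c$ as \textit{cells}. Their number $n$ satisfies $C_1\delta^{-4}\le n\le C_2\delta^{-4}$, with $C_1,C_2>0$. Choose a partition of unity $\psi_c$, supported in $B(x_c,2\delta)$ and equal to $1$ on $B(x_c,\delta/4)$, with $|\nabla^j\psi_c|\lesssim\delta^{-j}$. On $B(x_c,2\delta)$, we trivialize the bundles by radial parallel transport of an oriented orthonormal frame at $x_c$. Integrals of sections are taken in this trivialization.

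Given a large integer $N$, define $\delta$ by $N=mC_2\delta^{-4}$, and put $m'=\lceil mC_2/C_1\rceil$. Then $mn\le N\le m'n$. So we can write $N=\sum_cm_c$ with $m\le m_c\le m'$. There is a constant $\kappa>0$, depending only on $m'$, for which we can make the following choices.
\begin{itemize}
\item In each cell, we choose $m_c$ points $p$, called \textit{sites}, such that the balls $B(p,3\kappa\delta)$ are disjoint and lie in $B(x_c,\delta/8)$.
\item We choose a function $b_c$, supported in $B(x_c,\delta/4)\setminus B(x_c,\delta/8)$, with $\int b_c=\delta^4$ and $|\nabla^jb_c|\lesssim\delta^{-j}$.
\end{itemize}

\subsection{Approximate solutions}
The parameter is a family $T=(T_c)$ with $T_c\in\cS^+$ and $|T_c|\le t_0$. To $m-1$ of the sites of the cell $c$, we assign the charges $s_j(T_c)W_j$, $j\ge2$. To each of the others, we assign $s_1(T_c)W_1/(m_c-m+1)$. By \eqref{eq:span}, the charges in the cell add up to $T_c$. All the bubbles belong to a fixed compact family.

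Put $v_c=\delta^{-4}\int\psi_c$, which is bounded independently of $\delta$. Fix a constant $A$ such that
\begin{equation}\label{eq:A}
2v_c\sup|W^+(g_0)|\le A^2|c_0|t_0
\end{equation}
for all $c$ and all small $\delta$, and put $\epsilon=A\delta^2$. At each site, let $x$ be the normal coordinates of $g_0$ given by the chosen frame. Replace the ball $|x|<\epsilon$ by the core of the corresponding bubble. This produces $M\#NY$. With $\chi_\delta=\chi(x/\kappa\delta)$, define a metric $g=g_T$ by
$$g=\chi_\delta\,g_Y^\epsilon+(1-\chi_\delta)g_0$$
near each site, by $g=g_Y^\epsilon$ on the cores, and by $g=g_0$ elsewhere. The scale function is $\rho=\epsilon$ on the cores, $\rho=|x|$ for $\epsilon\le|x|\le\kappa\delta$, and $\rho=\kappa\delta$ elsewhere. All estimates below are uniform in $T$ and $c$.

\begin{lemma}\label{lem:mean}
The tensor $W^+(g)$ vanishes where $\rho<\kappa\delta$, and $|W^+(g)|_4\lesssim1$. Moreover,
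$$\delta^{-4}\int\psi_cW^+(g)=v_cW^+(g_0)(x_c)-A^2c_0T_c+O(\delta).$$
\end{lemma}

\begin{proof}
Consider a site of charge $W$. On the annulus $\kappa\delta\le|x|\le2\kappa\delta$, both $g_0-e$ and $g_Y^\epsilon-e$ are $O(\delta^2)$ in the norms $|\cdot|_j$. This gives the first assertions. We extend $D_e$ by zero on multiples of $e$. By \eqref{eq:expansion}, for $0<|x|\le2\kappa\delta$ we have
$$W^+(g)-W^+(g_0)=\epsilon^2D_e(\chi_\delta\Gamma_W)-D_e\bigl(\chi_\delta(g_0-e)\bigr)+O(\delta),$$
where $W^+(g)$ is read as zero for $|x|<\kappa\delta$. The first term on the right has integral $-c_0\epsilon^2W$, by Lemma \ref{lem:source} with $\Psi$ constant. The second has integral zero. Summing over the sites of the cell gives the formula.
\end{proof}

We introduce the weights
$$w=\delta^2(\delta/\rho)^{3/2},\qquad\tau=\delta^2(\delta/\rho)^2,\qquad\theta=\delta^{1/2}.$$
Since $\delta^2\lesssim\rho\lesssim\delta$, we have
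\begin{equation}\label{eq:weights}
\delta^2\lesssim w\lesssim\theta,\qquad\theta\tau\lesssim w .
\end{equation}
Also $\rho^2|\mathrm{Rm}(g)|_4\lesssim\tau$ everywhere, and $|g-g_0|_7\lesssim\tau$ outside the cores. In this section we use the norms
\begin{gather*}
\|f\|=\sup w^{-1}\rho^2|f|_4,\qquad\|\lambda\|=\max_c|\lambda_c|,\\
\|h\|=\sup\Bigl(\theta^{-1}|h|+(\theta w)^{-1/2}\rho|\nabla h|+w^{-1}\rho^2|\nabla^2h|_4\Bigr),
\end{gather*}
where $\lambda=(\lambda_c)$ and $\lambda_c\in\cS^+$. By \eqref{eq:structure} and \eqref{eq:weights}, the operator $D_g$ is uniformly bounded. For $h,h'$ in a fixed ball, the same formulas give
\begin{equation}\label{eq:quadratic}
\|Q_g(h)-Q_g(h')\|\lesssim\theta\,\|h-h'\| .
\end{equation}
By Lemma \ref{lem:mean}, $\|W^+(g)\|\lesssim1$.

Let $\xi$ be the function which equals $\chi(x/\delta^{5/4})$ near each site, $1$ on the cores, and $0$ elsewhere. Put
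$$\mu_c(f)=\delta^{-4}\int\psi_c(1-\xi)f .$$
Since $|f|\le\|f\|(\delta/\rho)^{7/2}$ and $7/2<4$, we have $|\mu_c(f)|\lesssim\|f\|$.

\begin{proposition}\label{prop:cells}
For small $\delta$, the operator $L(h,\lambda)=D_gh-\sum b_c\lambda_c$ has a right inverse $P$ which is uniformly bounded and depends continuously on $T$. If $Pf=(h,\lambda)$, then
$$|\lambda_c+\mu_c(f)|\lesssim\|f\|/|\log\delta| .$$
\end{proposition}

\begin{proof}
Let $\|f\|\le1$. We construct an approximate solution with $\lambda_c=-\mu_c(f)$.

\textit{The inner part.} On each bubble, $w$ is comparable to $\theta|y|^{3/2}$. We transfer $\xi f$ to $Y$ by \eqref{eq:conformal} and apply Lemma \ref{lem:green} (2). We multiply the solution by a logarithmic cutoff which equals $1$ for $\rho\le2\delta^{5/4}$ and vanishes for $\rho\ge\kappa\delta$. On its support, $g$ is the metric of the bubble. Summing over the sites, we obtain $h_{\rm in}$ with
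$$|h_{\rm in}|_6\lesssim w,\qquad\|D_gh_{\rm in}-\xi f\|\lesssim1/|\log\delta| .$$
In particular, $\|h_{\rm in}\|\lesssim1$.

\textit{The outer part.} Put $f_c=\psi_c(1-\xi)f+b_c\lambda_c$, and regard it as a section on $M$. It is supported in $B(x_c,2\delta)$, has integral zero, and has $L^1$-norm $O(\delta^4)$. Let $G$ and $\Pi$ be the operators of $(M,g_0)$, and put $h'=\sum Gf_c$. At distance $d\ge4\delta$ from $x_c$, the vanishing of the integral and \eqref{eq:green} give
$$|\nabla^iGf_c|\lesssim\delta^5d^{-3-i}.$$
At a given point, the sum of these bounds over all such cells is
$$O(\delta)\ \text{ for }i=0,\qquad O(\delta|\log\delta|)\ \text{ for }i=1,\qquad O(\delta^{2-i})\ \text{ for }i\ge2 .$$
The number of remaining cells is bounded. For them, $f_c$ vanishes where $\rho\le\delta^{5/4}$, and the computation in Lemma \ref{lem:green} (1) gives
$$|Gf_c|_6\lesssim\delta^2\bigl(\delta/\max(\rho,\delta^{5/4})\bigr)^{3/2}\le\min(w,\delta).$$
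Thus, outside the cores and with derivatives taken with respect to $g_0$,
\begin{equation}\label{eq:outer}
|h'|_6\lesssim\delta,\qquad\rho|\nabla h'|\lesssim w+\delta^2|\log\delta|,\qquad\rho^2|\nabla^2h'|_4\lesssim w .
\end{equation}
The kernel of $\Pi$ is smooth and each $f_c$ has integral zero. Hence $\Pi f_c=O(\delta^5)$ and $\Pi\sum f_c=O(\delta)$, in every $C^j$-norm of $g_0$.

Let $h_{\rm out}$ be obtained by cutting off $h'$ on the regions $\epsilon\le|x|\le2\epsilon$, where $\tau$ is comparable to $1$. This cutoff and the passage from $g_0$ to $g$ change the scaled derivatives in \eqref{eq:outer} by $O(\delta\tau)$. By \eqref{eq:weights}, we have $\delta\tau\lesssim\theta w$ and $\delta^2|\log\delta|\lesssim(\theta w)^{1/2}$. Therefore
$$\|h_{\rm out}\|\lesssim1,\qquad\Bigl\|D_gh_{\rm out}-\sum f_c\Bigr\|\lesssim\theta .$$

The linear map $P_0f=(h_{\rm in}+h_{\rm out},\lambda)$ is thus uniformly bounded, and $\|LP_0-I\|\lesssim1/|\log\delta|$. It is continuous in $T$ by Lemma \ref{lem:green} (2). The operator $P=P_0(LP_0)^{-1}$ has the required properties.
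\end{proof}

\subsection{Proof of Theorems \ref{thm:general} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $(h,\lambda)=Pf$. The equation
$$\cW_g(h)=\sum b_c\lambda_c$$
is equivalent to $f=-W^+(g)-Q_g(h)$. By \eqref{eq:quadratic}, for small $\delta$ the right-hand side is a contraction of the unit ball about $-W^+(g)$. Its fixed point depends continuously on $T$ and satisfies $\|f+W^+(g)\|\lesssim\theta$. Since $\xi W^+(g)=0$, Lemma \ref{lem:mean} and Proposition \ref{prop:cells} give
$$\lambda_c(T)=v_cW^+(g_0)(x_c)-A^2c_0T_c+O(1/|\log\delta|),$$
uniformly in $c$ and $T$. By \eqref{eq:A}, for small $\delta$ the continuous map
$$T\longmapsto\Bigl(T_c+\frac{\lambda_c(T)}{A^2c_0}\Bigr)_c$$
sends the product of the balls $|T_c|\le t_0$ into itself. By Brouwer's theorem it has a fixed point. There every $\lambda_c$ vanishes, so $g(e^h\cdot,\cdot)$ is an ASD metric on $M\#NY$.
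\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y=4K3$, with the metric of Theorem \ref{thm:K3}. It is unobstructed, and it is not locally conformally flat because its signature is nonzero. Apply Theorem \ref{thm:general} to the four manifolds $M\#rK3$, $r=0,1,2,3$. This gives ASD metrics on $M\#(4N+r)K3$ for all $N\gg0$.
\end{proof}

\section{Examples}\label{sec:examples}
Taubes used Theorem \ref{thm:Taubes} to realize every finitely presented group as the fundamental group of a compact complex threefold. Theorem \ref{thm:main} gives a spin refinement.

\begin{corollary}
Every finitely presented group is the fundamental group of a closed spin ASD four-manifold. It is also the fundamental group of a twistor space whose canonical bundle has a fourth root.
\end{corollary}

\begin{proof}
Embed a finite $2$-complex with the given fundamental group in $\R^5$, and let $M$ be the boundary of a smooth regular neighborhood. Then $M$ is spin and has the given fundamental group, and the same is true of $M\#kK3$. The twistor space of an ASD metric is a two-sphere bundle over the manifold. Its canonical bundle has a fourth root when the manifold is spin \cite{Hitchin}.
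\end{proof}

For the simply connected examples, we can also describe the local moduli.

\begin{corollary}
Let $k\ge4$. The infimum of $\int|W|^2$ on $kK3$ is attained. Near the conformal class given by Theorem \ref{thm:K3}, the moduli space of ASD conformal structures is an orbifold of dimension $67k-15$.
\end{corollary}

\begin{proof}
The first statement follows from the signature formula \cite{AHS}. The conformal group is compact because the manifold is not a sphere. It is finite because a spin manifold with nonzero $\hat A$-genus has no nontrivial circle action \cite{AH}. Since the metric is unobstructed, the moduli space is locally an orbifold of dimension $-\frac12(15\chi+29\sigma)$ \cite{KK}. Here the Euler characteristic is $\chi=22k+2$ and the signature is $\sigma=-16k$.
\end{proof}

\end{document}
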